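# Hydrodynamic limit of interacting Brownian particles with births and deaths in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider particles on a large torus of dimension $d\ge2$ that follow an overdamped Langevin dynamics with a finite-range pair potential, and that may also be born and die. We prove that, under diffusive scaling, their density converges to the unique solution of a nonlinear diffusion equation governed by the thermodynamic pressure. The result holds at every density and temperature, for all initial laws with bounded entropy per unit volume, whether or not the system has phase transitions. Without births and deaths, it carries Varadhan's one-dimensional theorem to all dimensions. The main step is a higher integrability estimate for the microscopic stress. Our examples include truncated Lennard-Jones potentials and smooth repulsive potentials with a nondegenerate maximum at the origin.

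## 1 Introduction

Birth-death-move processes add a continuous motion to the spatial birth-death processes of Preston (1975). Lavancier, Le Guével and Manent (2022) proved their geometric ergodicity under conditions on the jump intensities. They also showed how Gibbs births and Langevin motions combine to preserve a Gibbs measure in a bounded window. This leaves open how a large system relaxes, and what the motion contributes. For births and deaths alone, estimates that are uniform in the volume are known in regimes without phase transitions (Kondratiev et al., 2013; Göbel et al., 2026). We determine the macroscopic evolution without such a restriction.

The main difficulty is already present for the motion alone. The density of interacting Brownian particles is expected to solve $\partial_t\rho=\Delta P(\rho)$, where $P$ is the pressure (Spohn, 1991). In dimension one, this was proved by Rost (1984) for hard rods and by Varadhan (1991) for smooth repulsive potentials. In higher dimensions, Uchiyama (2000) derived the equation conditionally on a moment bound for the local density along the evolution. The relative entropy method of Yau (1991), used by Tremoulet (2002) for the kinetic version of the model, needs a smooth solution and an initial state in local equilibrium. It does not reach phase coexistence, which is expected for Lennard-Jones systems (see He et al., 2025). To our knowledge, no unconditional analogue of Varadhan's theorem was known for $d\ge2$.

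The obstruction is that entropy bounds the microscopic stress only in $L^1$. A finite part of the stress could be carried by thin, highly compressed chains of particles, which are invisible to local equilibrium. We exclude this in two steps. First, a particle squeezed along one direction is unstable in the transverse directions, so the entropy production forces a large stress to be uniformly positive definite. Second, a uniformly positive definite tensor with small divergence cannot concentrate. The second principle is familiar in analysis (Fabes and Stroock, 1984; Serre, 2018; Guerra et al., 2024). Here the divergence is small only in an averaged sense. We therefore test it against a random field, as in the pressure estimates of Lions (1998), but with the Laplacian replaced by Pucci's operator.

Section 2 introduces the model. Section 3 states the limit theorem and deduces it from three results, following the scheme of Guo, Papanicolaou and Varadhan (1988). Section 4 returns to the examples and describes the limits of the method. The higher integrability estimate is proved in Appendix A, local equilibrium in Appendix B, and uniqueness for the limit equation in Appendix C.

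## 2 Birth-death-move processes with Langevin motions

### 2.1 Pair potentials

Let $d\ge2$ and $V(x)=\phi(|x|)$, where $\phi$ vanishes on $[R,\infty)$ for some $R\ge1$. We assume one of the following.

**(B)** $V\in C^2(\mathbb R^d)$, $\phi$ is non-increasing and $\phi''(0)<0$. We set $s=0$ and $p=2$.

**(S)** $\phi\in C^2(0,\infty)$ and, for some $s>d$ and $c,C>0$, we have $cr^{-s-2}\le\phi''(r)\le Cr^{-s-2}$ for all small $r$. We set $p=1+s/d>2$.

Both classes are stable under multiplication by a positive constant, so we absorb the temperature in $V$. Condition (S) puts no restriction on the sign of $\phi$ away from the origin.

**Example 1** *(soft repulsion)*: $\phi(r)=\beta(1-r^2)_+^3$ satisfies (B) for all $\beta>0$.

**Example 2** *(Lennard-Jones potentials)*: let $\zeta\geq 0$ be a smooth compactly supported function equal to $1$ near $0$. For $d\le11$, both $\beta(r^{-12}-r^{-6})\zeta(r)$ and $\beta r^{-12}\zeta(r)$ satisfy (S).

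### 2.2 The dynamics

Let $\mathbb T_N=\mathbb R^d/N\mathbb Z^d$, with $N$ a large integer. We identify a configuration $\omega=\{x_1,\dots,x_n\}\subset\mathbb T_N$ with its counting measure, and write
$$x_{ij}=x_i-x_j,\qquad H(\omega)=\sum_{i<j}V(x_{ij}),\qquad U(x,\omega)=\sum_iV(x-x_i).$$
Fix $z>0$ and $\kappa\ge0$. **When $\kappa>0$ we assume $V\ge0$.** The process $(X_t)_{t\ge0}$ has generator
$$\mathcal A_NG=N^2\sum_i(\Delta_iG-\nabla_iH\cdot\nabla_iG)+\kappa z\!\int_{\mathbb T_N}\!e^{-U(x,\omega)}\big(G(\omega\cup x)-G(\omega)\big)dx+\kappa\sum_i\big(G(\omega\setminus x_i)-G(\omega)\big).$$
The three terms are a Langevin motion, Gibbs births and uniform deaths. Their relative scaling is the one used on the lattice by De Masi et al. (1986). The case $\kappa=0$ is the system of interacting Brownian particles.

The process does not explode, since the total birth rate is bounded. It is reversible for the Gibbs measure $\mu_N$, whose density is proportional to $z^ne^{-H}$ with respect to the unit rate Poisson process. Its Dirichlet form is $N^2\int\sum_i|\nabla_iG|^2d\mu_N$ plus a jump part. Under (S), collisions have zero capacity, as cutoff functions of $H$ show. They therefore do not occur when the initial law is absolutely continuous (Fukushima et al., 2011).

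### 2.3 Thermodynamic functions

Let $Z(\Lambda,n)=\frac1{n!}\int_{\Lambda^n}e^{-H}$ for $\Lambda\subset\mathbb R^d$. The potential is stable, by Lemma 3 below. We use two classical facts (Ruelle, 1969, Sections 3.4 and 4.3).

First, there is a continuous convex function $F$ on $[0,\infty)$, with $F(0)=0$, such that
$$|\Lambda|^{-1}\log Z(\Lambda,n)\to-F(\rho)\tag{1}$$
whenever $\Lambda$ runs through growing dilates of a fixed parallelepiped and $n/|\Lambda|\to\rho$. Second, $F(\rho)-\rho(\log\rho-1)$ is analytic near $0$ and vanishes there to second order. We set
$$P(\rho)=\rho F'(\rho)-F(\rho),\qquad a(\rho)=\rho e^{-F'(\rho)},\qquad P(0)=0,\quad a(0)=1.$$

**Proposition 1.** *The function $F$ is $C^1$ on $(0,\infty)$. The pressure $P$ is continuous, non-decreasing, and satisfies $c\rho^p-C\le P(\rho)\le C(1+\rho^p)$. The function $a$ is affine on every interval where $P$ is constant. If $V\ge0$, then $a$ is Lipschitz with values in $[0,1]$.*

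The proof is in Appendix B. An interval on which $P$ is constant corresponds to a first-order phase transition.

## 3 Hydrodynamic limit

### 3.1 Main result

Let $\pi^N_t=N^{-d}\sum_{x\in X_t}\delta_{x/N}$, a measure on the unit torus $\mathbb T$. Fix $t_0>0$.

**Definition 1.** A weak solution of
$$\partial_t\rho=\Delta P(\rho)+\kappa\big(z\,a(\rho)-\rho\big)\tag{2}$$
is a bounded, weakly continuous path $(\rho_t)_{t\le t_0}$ of non-negative functions in $L^p(\mathbb T)$ such that, for all smooth $J$ and all $t\le t_0$,
$$\int(\rho_t-\rho_0)J=\int_0^t\!\!\int\Big(P(\rho_u)\Delta J+\kappa\big(za(\rho_u)-\rho_u\big)J\Big)\,dx\,du .$$

**Theorem 2.** *Assume (B) or (S). Suppose that the law of $X_0$ has relative entropy $O(N^d)$ with respect to $\mu_N$, and that $\pi_0^N$ converges weakly in probability to a deterministic measure $\rho_0(x)dx$. Then (2) has a unique weak solution starting from $\rho_0$ and, for all $J\in C(\mathbb T)$,*
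$$\sup_{t\le t_0}\Big|\pi^N_t(J)-\int\rho_tJ\Big|\longrightarrow0\quad\text{in probability.}$$

### 3.2 The microscopic stress

The stress of Irving and Kirkwood (1950) is the symmetric matrix-valued measure
$$\sigma=\omega\,\mathrm{Id}-\frac12\sum_{i\ne j}x_{ij}\otimes\nabla V(x_{ij})\int_0^1\delta_{x_j+tx_{ij}}\,dt .$$
For any $C^1$ vector field $v$ on $\mathbb T_N$, it satisfies
$$\sum_i\big(\operatorname{div}v(x_i)-v(x_i)\cdot\nabla_iH\big)=\int\nabla v:d\sigma.\tag{3}$$

To measure its size, we give each particle a length $r_i$ and a load $q_i$.

- Under (B), fix $r_0\in(0,1]$ with $\phi''<0$ on $[0,r_0]$. Set $r_i=1$ and $q_i=\sum_j(1-|x_{ij}|/r_0)_+$, the term $j=i$ included.
- Under (S), set $r_i=1\wedge\min_{j\ne i}|x_{ij}|$ and $q_i=r_i^{-s}$.

In both cases $1\le r_i^{-2}\le q_i$. Let $Q=\sum_iq_i\delta_{x_i}$, with total mass $|Q|$.

**Lemma 3.** *Let $B$ be a unit cube and $B^+$ its $2R$-neighbourhood. Then*
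$$\omega(B)^p\le CQ(B),\qquad\sum_{x_i\in B}\ \sum_{j\neq i:\,|x_{ij}|\le2R}|x_{ij}|^{-s}\le CQ(B^+),\qquad c|Q|-Cn\le H\le C|Q|.$$

Let $\chi$ be the probability density on $\mathbb T_N$ proportional to $e^{-|x|}$. Set
$$T=1+\chi*Q,\qquad S=\chi*\sigma .$$
Lemma 3 and Jensen's inequality give, for some constant $\lambda_1$,
$$(\chi*\omega)^p\le CT,\qquad|S|\le\chi*|\sigma|\le\lambda_1T.\tag{4}$$
We write $\langle\cdot\rangle$ for the average over $\mathbb T_N$, and $\|\cdot\|_r$ for the associated norms.

Let $\mathcal K_N(A)$ be the set of functions $f\ge0$ on configurations such that
$$\int f\,d\mu_N\le1,\qquad f=0\text{ on }\{|Q|>AN^d\},\qquad I(f):=4\int\sum_i|\nabla_i\sqrt f|^2d\mu_N\le AN^{d-2}.$$
We denote by $\mathbb E_f$ the integral against $f\mu_N$. Constants may depend on $A$, but never on $N$ or $f$. The central estimate is the following.

**Theorem 4.** *Let $\delta=1/(2d)$. Then $\mathbb E_f\langle T^{1+\delta}\rangle\le C$ for all $f\in\mathcal K_N(A)$.*

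It allows us to close the equation. Let $k_\varepsilon$ be the heat kernel of $\mathbb T_N$ at time $\varepsilon^2N^2$.

**Proposition 5.** *We have*
$$\lim_{\varepsilon\to0}\limsup_{N\to\infty}\sup_{f\in\mathcal K_N(A)}\mathbb E_f\big\langle|k_\varepsilon*\sigma-P(k_\varepsilon*\omega)\mathrm{Id}|\big\rangle=0 .$$
*If $V\ge0$, the same holds for $|k_\varepsilon*e^{-U(\cdot,\omega)}-a(k_\varepsilon*\omega)|$.*

**Proposition 6.** *Equation (2) has at most one weak solution with a given initial value.*

### 3.3 Proof of Theorem 2

Let $f_t$ be the density of $X_t$ with respect to $\mu_N$. The entropy bound shows that the event $\{f_0(X_0)>e^{A_0N^d}\}$ has probability $O(1/A_0)$. We may condition on its complement and let $A_0\to\infty$ at the end. By reversibility, we can thus assume $f_t\le2e^{A_0N^d}$ for all $t$.

Lemma 3 gives $\int e^{c|Q|}d\mu_N\le e^{CN^d}$. Hence, for $A_1$ large,
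$$\sup_t\mathbb E_{f_t}\big[|Q|^3\mathbf 1_{|Q|>A_1N^d}\big]\to0.\tag{5}$$
The jumps contribute a non-negative term to the entropy production, so $N^2\int_0^{t_0}I(f_t)dt\le CN^d$. By convexity, the time average $\bar f$ of $f_t$ over $[0,t_0]$ satisfies $I(\bar f)\le CN^{d-2}$.

Take a Lipschitz function $0\le\zeta\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set $f=\bar f\,\zeta(|Q|/(A_1N^d))^2$. We have $\sum_i\big|\nabla_i|Q|\big|^2\le C\sum_ir_i^{-2}|Q|^2\le C|Q|^3$. So (5) shows that $f\in\mathcal K_N(A)$ for a fixed $A$, and that $\mathbb E_{\bar f-f}\langle T\rangle\to0$.

Let $J$ be smooth. By (3), $\pi_t^N(J)$ is the sum of a martingale with variance $O(N^{-d})$ and a process with drift
$$N^{-d}\int\nabla^2J(x/N):d\sigma+\kappa z\big\langle J(\cdot/N)e^{-U}\big\rangle-\kappa\pi^N_t(J).$$
This drift is bounded by $C\langle T\rangle$, whose second moment is bounded by (5). Therefore $(\pi^N)$ is tight, and its limit points are continuous paths. For fixed $\varepsilon$ and large $N$, (4) gives $\langle(k_\varepsilon*\omega)^p\rangle\le C\langle T\rangle$. By (5), the limit paths have densities $\rho_t$ that are bounded in $L^p$.

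In the drift, we may convolve $\sigma$ and $e^{-U}$ with $k_\varepsilon$, with an error that vanishes with $\varepsilon$. We then apply Proposition 5 to $f$ and let $N\to\infty$. Every limit point satisfies the identity of Definition 1 with $P(e^{\varepsilon^2\Delta}\rho)$ and $a(e^{\varepsilon^2\Delta}\rho)$ in place of $P(\rho)$ and $a(\rho)$, up to an error that tends to $0$ in probability as $\varepsilon\to0$. Since $\rho$ is bounded in $L^p$, these functions converge in $L^1$ to $P(\rho)$ and $a(\rho)$. All limit points are thus weak solutions, and Proposition 6 concludes the proof. ∎

## 4 Application to pairwise interaction processes

The entropy assumption is mild. By Lemma 3, it holds whenever the initial law has mean load $O(N^d)$ and relative entropy $O(N^d)$ with respect to the Poisson process. No local equilibrium is required.

**Example 2 (continued).** For $\kappa=0$, the truncated Lennard-Jones fluid follows $\partial_t\rho=\Delta P(\rho)$ in dimensions two and three at every temperature. If $P$ is constant on an interval, this is a Stefan-type problem.

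**Example 1 (continued).** For $\kappa>0$, the birth-death-move process follows (2), as it does for the repulsive potential of Example 2. This describes what the motion does at the macroscopic scale: it equalises the pressure. If $F'=\log z$ on an interval, every profile with values in that interval is stationary. At such a coexistence point, the motion does not select a phase on this time scale.

Our assumptions exclude potentials that are flat at the origin, such as the regularised Strauss potential, as well as hard spheres. For these, the instability of Lemma 7 below is missing. We also do not treat potentials of infinite range, or births for attractive potentials.

## A Appendix: higher integrability of the stress

### A.1 Proof of Lemma 3

Under (B), cut $B$ into cubes of diameter at most $r_0/2$ and use the Cauchy-Schwarz inequality. This gives the first bound, which implies the second. The third follows because $V$ is bounded, non-negative, and bounded below by a positive constant on the ball of radius $r_0$.

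Under (S), the balls $B(x_i,r_i/2)$ are disjoint, so $\sum_{x_i\in B}r_i^d\le C$. Hölder's inequality gives the first bound. For fixed $i$, the points $x_j$ with $r_j\ge r_i$ are $r_i$-separated. Since $s>d$, the sum of $|x_{ij}|^{-s}$ over those $j\neq i$ is at most $Cq_i$. Charging each pair to the particle with the smaller length gives the second bound.

Finally, $c|x|^{-s}-C\le V(x)\le C|x|^{-s}$ for $|x|\le R$. As $p>2$, the number of interacting pairs is at most $\eta|Q|+C_\eta n$ for any $\eta>0$. The third bound follows. ∎

### A.2 A large stress is positive definite

Let $f\in\mathcal K_N(A)$. Let $(v_i)$ be a permutation equivariant vector field on configurations that is Lipschitz near the support of $f$. Integration by parts gives
$$\Big|\mathbb E_f\sum_i(v_i\cdot\nabla_iH-\operatorname{div}_iv_i)\Big|\le\Big(I(f)\,\mathbb E_f\sum_i|v_i|^2\Big)^{1/2}.\tag{6}$$

We shall use the bounds
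$$|\nabla_iT(y)|\le Cr_i^{-1}\min\{T(y),\chi(x_i-y)T(x_i)\},\qquad|\nabla_iS(y)|\le Cr_i^{-1}T(y).\tag{7}$$
To check the first, note that $q_j$ depends on $x_i$ only if $|x_{ij}|\le1$, and that $|\nabla\chi|\le\chi$. Under (S), $|\nabla_iq_j|\le sq_j/r_i$. Under (B), $\sum_j|\nabla_iq_j|\le C\omega(B(x_i,1))$. In both cases $|\nabla_iT(y)|\le Cr_i^{-1}\sum_{|x_{ij}|\le1}\chi(x_j-y)q_j$. The second bound follows from Lemma 3.

For a unit vector $e$, let $\partial_{e,i}=e\cdot\nabla_i$ and
$$D_e(y)=-\sum_i\chi(x_i-y)\,r_i^2\,\partial_{e,i}^2H .$$
The next lemma says that a heavy load with little stress in direction $e$ is unstable in that direction.

**Lemma 7.** *There are $c_0,\gamma,C>0$ such that $D_e+\gamma\,e\cdot Se\ge c_0T-C$ for all $e$ and all configurations.*

*Proof.* For $|x|=r$ and $\alpha=(x\cdot e)^2/r^2$, we have
$$\partial_e^2V=\alpha\phi''+(1-\alpha)\phi'/r,\qquad e\cdot(x\otimes\nabla V)e=\alpha r\phi'.$$
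Write $\chi_i=\chi(x_i-y)$. The weight $\int_0^1\chi(x_j+tx_{ij}-y)dt$ of an interacting pair in $S(y)$ lies between $e^{-R}\chi_i$ and $e^R\chi_i$.

Assume (B). Since $\phi'\le0$, the equality $\phi'(r)=0$ with $r>0$ forces $\phi''(r)=0$. By compactness, $\phi''\le\eta+C_\eta r|\phi'|$ on $[r_0,R]$ for any $\eta>0$. Hence, for $r\le R$,
$$-\partial^2_eV+C_\eta\,\alpha r|\phi'|\ge c\mathbf 1_{r\le r_0}-\eta,$$
with $c$ independent of $\eta$. Summing over pairs and using Lemma 3, we get
$$D_e+\gamma\,e\cdot Se\ge c\sum_i\chi_i(q_i-1)-C\eta T$$
for $\gamma$ large, depending on $\eta$. We take $\eta$ small and use $\sum_i\chi_i\le CT^{1/2}$.

Assume (S). For $r\le R$,
$$-\partial_e^2V\ge(c-C\alpha)r^{-s-2}-C,\qquad-r\phi'\ge cr^{-s}-C.$$
Since $r_i\le1\wedge|x_{ij}|$, the negative term $-C\alpha r_i^2|x_{ij}|^{-s-2}$ is absorbed by the stress when $\gamma$ is large. Among the remaining positive terms we keep only the nearest neighbour of each particle, and obtain
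$$D_e+\gamma\,e\cdot Se\ge c\sum_i\chi_iq_i-C\sum_i\chi_i\,\omega(B(x_i,R)).$$
The last sum is at most $CT^{2/p}$, and $p>2$. ∎

Set $g=T^\delta$ and $\lambda_0=\min\{\lambda_1,c_0/(6\gamma)\}$. Let $\mathcal D$ be the random set of points $y$ at which the matrix inequality $S(y)\ge\lambda_0T(y)\mathrm{Id}$ fails.

**Lemma 8.** *We have $\mathbb E_f\langle T^{1+\delta}\mathbf 1_{\mathcal D}\rangle\le C$ for all $f\in\mathcal K_N(A)$.*

*Proof.* Fix $e$. Let $0\le\zeta\le1$ be Lipschitz, equal to $1$ on $(-\infty,2\lambda_0]$ and to $0$ on $[3\lambda_0,\infty)$. Define
$$G_e=g\,\zeta(e\cdot Se/T)^2,\qquad\theta_i=(\chi*G_e)(x_i),\qquad\bar\theta_i=(\chi*g)(x_i).$$
By (7), $|\nabla_iG_e|\le Cr_i^{-1}(gG_e)^{1/2}$. The Cauchy-Schwarz inequality and $|\nabla_ir_i|\le1$ then give
$$|\nabla_i(\theta_ir_i^2)|\le Cr_i(\theta_i\bar\theta_i)^{1/2}.$$

Apply (6) to $v_i=\theta_ir_i^2(\partial_{e,i}H)\,e$, and let $Y=\sum_i\theta_ir_i^2(\partial_{e,i}H)^2$. We have
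$$\sum_i(v_i\cdot\nabla_iH-\operatorname{div}_iv_i)\ge\frac Y2+N^d\langle G_eD_e\rangle-C\sum_i\bar\theta_i .$$
On the support of $f$, we have $T\le CN^d$. Thus $\theta_i\le CN^{1/2}$ and $\sum_i|v_i|^2\le CN^{1/2}Y$. The right side of (6) is therefore at most $\frac12\mathbb E_fY+CN^{1/2}I(f)$. Moreover, (4) gives $\sum_i\bar\theta_i\le CN^d\langle T^{\delta+1/2}\rangle\le CN^d$. It follows that
$$\mathbb E_f\langle G_eD_e\rangle\le C.$$

Where $G_e\neq0$, Lemma 7 gives $D_e\ge c_0T/2-C$. Hence $\mathbb E_f\langle G_eT\rangle\le C$.

Now let $e$ run through a finite $\lambda_0/(2\lambda_1)$-net of the sphere. At each point of $\mathcal D$, some $e$ in the net satisfies $e\cdot Se\le2\lambda_0T$, so that $G_e=g$. Summing over the net proves the lemma. ∎

### A.3 A nonlinear test function

Let $\mathcal M(X)=\min\{\operatorname{tr}(MX):\lambda_0\mathrm{Id}\le M\le\lambda_1\mathrm{Id}\}$ be Pucci's operator. It is concave and uniformly elliptic. We use the following results from Caffarelli and Cabré (1995, Chapters 3, 4 and 6–8).

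- Viscosity solutions of $\mathcal M(\nabla^2u)=h$ are $C^2$ when $h$ is Hölder continuous.
- For $d<r<\infty$, they satisfy $\|u\|_{W^{2,r}(B_{1/2})}\le C(\|u\|_{L^\infty(B_1)}+\|h\|_{L^r(B_1)})$.
- Let $M(x)$ be measurable with $\lambda_0\mathrm{Id}\le M\le\lambda_1\mathrm{Id}$, and let $w\in C^2$. If $w\ge0$ on $B_{2r}$, then $\sup_{B_r}w\le C(\inf_{B_r}w+r^2\|\operatorname{tr}(M\nabla^2w)\|_\infty)$. This is the Harnack inequality.
- For such $M$, if $w\le0$ on $\partial B_r$ and $\operatorname{tr}(M\nabla^2w)\ge h$ on $\{w>0\}$, then $\sup_{B_r}w\le Cr\|h\|_{L^d(B_r)}$. This is the Alexandrov-Bakelman-Pucci estimate.

**Lemma 9.** *For Lipschitz $h$ on $\mathbb T_N$, the equation $\mathcal M(\nabla^2u)-N^{-2}u=h$ has a unique $C^2$ solution $u[h]$. It satisfies*
$$N^{-2}\|u\|_\infty+N^{-1}\|\nabla u\|_\infty\le C\|h\|_{2d},\qquad\|\nabla^2u\|_{2d+1}\le C\|h\|_{2d+1}.\tag{8}$$
*Moreover, if $|h-h'|\le b\,e^{-\delta|\cdot-x|}$ for some $x\in\mathbb T_N$ and $b>0$, then*
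$$\big|\chi*\nabla(u[h]-u[h'])\big|(x)\le Cb.\tag{9}$$

*Proof.* Existence and uniqueness follow from the comparison principle, Perron's method and the regularity just recalled.

For (8), rescale to $N=1$ and extend periodically. Write $\mathcal M(\nabla^2u)=\operatorname{tr}(M\nabla^2u)$. Suppose that $m=\max u=u(x_0)>0$, and set $\eta=1/(4d\lambda_1)$. The function
$$w=u-m/2-\eta m|x-x_0|^2$$
is negative on $\partial B(x_0,\eta^{-1/2})$ and satisfies $\operatorname{tr}(M\nabla^2w)\ge h$ on $\{w>0\}$. Hence $m\le C\|h\|_d$. The same argument applies to $-u$. The $W^{2,r}$ estimate and Morrey's inequality give (8).

For (9), suppose first that $h-h'$ is supported in $B(x,r)$. The difference $w=u[h]-u[h']$ solves $\operatorname{tr}(M\nabla^2w)-N^{-2}w=h-h'$ for some admissible measurable $M$. Exchanging $h$ and $h'$ if necessary, we may assume $m=\|w\|_\infty=w(x_*)>0$. At $x_*$ we have $N^{-2}m\le h'-h$. It follows that $x_*\in B(x,r)$ and that
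$$|\operatorname{tr}(M\nabla^2w)|\le2\|h-h'\|_\infty\quad\text{everywhere.}$$
The function $m-w$ is non-negative and vanishes at $x_*$. The Harnack inequality yields
$$\operatorname{osc}_{B(x,r)}w\le Cr^2\|h-h'\|_\infty .$$

In general, use a partition of unity to split $h-h'$ into Lipschitz pieces, the $k$-th being supported in $B(x,k+1)$ and bounded by $Cbe^{-\delta k}$. Adding the pieces one at a time gives $\operatorname{osc}_{B(x,r)}w\le Cb(1+r)^2$ for all $r$. Since $\chi*\nabla w=\nabla\chi*(w-w(x))$ and $|\nabla\chi|\le\chi$, this implies (9). ∎

### A.4 Proof of Theorem 4

For each configuration, let $u=u[g]$ and $v=\chi*\nabla u$. On the support of $f$, we have $\|g\|_{2d}=\langle T\rangle^\delta\le C$. So (8) gives
$$\|u\|_\infty\le CN^2,\qquad\|v\|_\infty\le CN.$$

We apply (6) to $v_i=v(x_i)$. This field is Lipschitz near the support of $f$, because $\|u[h]-u[h']\|_\infty\le N^2\|h-h'\|_\infty$. Its divergence is
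$$\operatorname{div}_iv_i=(\operatorname{div}v)(x_i)+\mathfrak r_i,$$
where $\mathfrak r_i$ comes from the dependence of $u$ on $x_i$. By (7),
$$|\nabla_ig(y)|\le Cr_i^{-1}T(x_i)^\delta e^{-\delta|y-x_i|}.$$
Hence (9) gives $|\mathfrak r_i|\le Cr_i^{-1}T(x_i)^\delta$.

In the unit ball $B$ centred at $y$, we have $T(x_i)\le CT(y)$ and
$$\sum_{x_i\in B}r_i^{-1}\le(Q(B)\,\omega(B))^{1/2}\le CT(y)^{3/4}.$$
As $\delta\le1/4$, we conclude that $\sum_i|\mathfrak r_i|\le CN^d\langle T\rangle\le CN^d$.

The right side of (6) is at most $C(N^{d-2}\cdot N^d\cdot N^2)^{1/2}=CN^d$. By (3), we therefore have
$$\big|\mathbb E_f\langle S:\nabla^2u\rangle\big|\le C.\tag{10}$$

Outside $\mathcal D$, the matrix $S/T$ is admissible in the definition of $\mathcal M$, so
$$S:\nabla^2u\ge T\,\mathcal M(\nabla^2u)\ge T^{1+\delta}-CT.$$
On $\mathcal D$, we have $S:\nabla^2u\ge-CT|\nabla^2u|$. Let $m=\mathbb E_f\langle T^{1+\delta}\rangle$, which is finite. The exponents $1+\delta$ and $2d+1$ are conjugate, and $g^{2d+1}=T^{1+\delta}$. So (10), Lemma 8, Hölder's inequality and (8) give
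$$m\le C+C\,\mathbb E_f\langle T\mathbf 1_{\mathcal D}|\nabla^2u|\rangle\le C+Cm^{1/(2d+1)}.$$
Hence $m\le C$. ∎

## B Appendix: local equilibrium

Throughout this appendix, statements involving $a$, $b_\ell$ or $e^{-U}$ concern only the case $V\ge0$.

### B.1 Equilibrium estimates

Let $\Lambda=[-\ell/2,\ell/2]^d$. For a configuration of $n$ points in $\Lambda$, set
$$\sigma_\ell=\ell^{-d}\Big(n\,\mathrm{Id}-\sum_{i<j}x_{ij}\otimes\nabla V(x_{ij})\Big),\qquad b_\ell=\ell^{-d}\int_\Lambda e^{-U(x,\omega)}dx.$$
For $E\subset\Lambda^n$, write $Z(E)=\frac1{n!}\int_Ee^{-H}$. By Lemma 3, when $n/\ell^d$ is bounded and $M$ is large, the set $\{|Q|>M\ell^d\}$ carries a vanishing fraction of $Z(\Lambda,n)$.

The next lemma uses a deformation argument in the spirit of Dobrushin and Minlos (1967) and an insertion argument of Ginibre (1967). For a related virial theorem, see Uchiyama (2000).

**Lemma 10.** *Let $\ell\to\infty$ and $n/\ell^d\to\rho$. Let $E_\ell\subset\Lambda^n$ satisfy $|Q|\le M\ell^d$ on $E_\ell$ and $\ell^{-d}\log Z(E_\ell)\to-F(\rho)$. Then $F$ is differentiable at $\rho$ if $\rho>0$, and*
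$$\inf_{E_\ell}\big(|\sigma_\ell-P(\rho)\mathrm{Id}|+|b_\ell-a(\rho)|\big)\to0 .$$

*Proof.* The pair $(\sigma_\ell,b_\ell)$ is bounded on $E_\ell$. Split $E_\ell$ into polynomially many pieces on which it varies by at most $1/\ell$, keep the heaviest piece, and pass to a subsequence. We may then assume that it converges uniformly on $E_\ell$ to some $(\sigma_*,b_*)$, which we must identify.

Let $B$ be a symmetric matrix of norm at most one, and let $|t|\le1/2$. Change variables by $x\mapsto e^{tB}x$ and expand $H$ to second order. By Lemma 3,
$$Z(e^{tB}\Lambda,n)\ge Z(E_\ell)\exp\big(\ell^d(t\,B:\sigma_*-CMt^2+o(1))\big).$$
By (1), this implies
$$-e^{t\operatorname{tr}B}F(\rho e^{-t\operatorname{tr}B})\ge-F(\rho)+t\,B:\sigma_*-CMt^2 .$$
If $\rho=0$, we get $\sigma_*=0$. Let $\rho>0$. Traceless matrices $B$ show that $\sigma_*$ is a multiple of $\mathrm{Id}$. Taking $B=\mathrm{Id}/d$ and both signs of $t$ gives
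$$\rho F'_-(\rho)-F(\rho)\ge\operatorname{tr}\sigma_*/d\ge\rho F'_+(\rho)-F(\rho).$$
As $F$ is convex, both inequalities are equalities. So $F$ is differentiable at $\rho$ and $\sigma_*=P(\rho)\mathrm{Id}$. The sets $\{|Q|\le M\ell^d\}$ with $M$ large are admissible for every $\rho$. Thus $F$ is $C^1$ on $(0,\infty)$.

Now let $V\ge0$, and let $v_R$ be the volume of a ball of radius $R$. Adding a particle decreases $\ell^db_\ell$ by at most $v_R$. In particular $b_*=1$ if $\rho=0$. Let $\rho>0$ and $m=\lfloor t\ell^d\rfloor$ with $t$ small. If $b_*>0$, inserting $m$ particles one at a time gives
$$(n+m)!\,Z(\Lambda,n+m)\ge n!\,Z(E_\ell)\prod_{j<m}\big(\ell^d\inf_{E_\ell}b_\ell-jv_R\big).$$
In the limit,
$$\int_\rho^{\rho+t}\log a\ge\int_0^t\log(b_*-v_Ru)\,du.\tag{11}$$
Letting $t\to0$ shows that $b_*\le a(\rho)$, which is also true if $b_*=0$.

Deleting the last $m$ particles and discarding their mutual interactions gives
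$$n!\,Z(E_\ell)\le(n-m)!\,Z(\Lambda,n-m)\big(\ell^d\sup_{E_\ell}b_\ell+mv_R\big)^m.$$
Thus $\int_{\rho-t}^\rho\log a\le t\log(b_*+v_Rt)$, and so $b_*\ge a(\rho)$. ∎

### B.2 Proof of Proposition 1

We have seen that $F$ is $C^1$. Since $dP=\rho\,dF'$, the pressure is non-decreasing, and $F'$ is constant wherever $P$ is. On such an interval, $a$ is affine.

Lemma 3 gives $F\ge c\rho^p-C$. Placing the particles near the sites of a lattice of spacing $\rho^{-1/d}$ gives $F\le C(1+\rho^p)$. By convexity, for $0<\eta<1$,
$$\eta F(\rho)-F(\eta\rho)\le P(\rho)\le F(2\rho)-2F(\rho).$$
With $\eta$ small, this proves the bounds on $P$. It also proves continuity at $0$.

Let $V\ge0$. Then $a(\rho)=b_*\in[0,1]$. By (11), there are arbitrarily small $u>0$ with $a(\rho+u)\ge a(\rho)-v_Ru$. As $a$ is continuous, $a(\rho)+v_R\rho$ is non-decreasing. In the other direction, the monotonicity of $F'$ gives $a(\rho')-a(\rho)\le(\rho'-\rho)/\rho$ for $\rho'>\rho$. Since $a$ is analytic near $0$, it is Lipschitz. ∎

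### B.3 Replacement on microscopic blocks

Let $\psi$ be the convolution of $\ell^{-d}\mathbf 1_\Lambda$ with a fixed smooth even probability density supported in the unit ball. Set $\rho_\ell=\psi*\omega$. By (4) and Theorem 4, both $\psi*\sigma$ and $\rho_\ell^p$ are bounded in $L^{1+\delta}$, uniformly in $\ell$, $N$ and $f$. Here integrals are taken with respect to $\mathbb E_f\langle\cdot\rangle$.

**Lemma 11.** *We have*
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\sup_{f\in\mathcal K_N(A)}\mathbb E_f\big\langle|\psi*\sigma-P(\rho_\ell)\mathrm{Id}|^{1+\delta/2}+|\psi*e^{-U}-a(\rho_\ell)|\big\rangle=0 .$$

*Proof.* By the moment bound, it suffices to prove convergence in measure. Compute $n$, $\sigma_\ell$ and $b_\ell$ from the particles in $y+\Lambda$. Then $n/\ell^d$, $\sigma_\ell$ and $b_\ell$ differ from $\rho_\ell(y)$, $\psi*\sigma(y)$ and $\psi*e^{-U}(y)$ by boundary terms, whose average over $y$ is $O(1/\ell)$.

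Fix $\eta,M>0$. Let $\mathcal B_y$ be the event that
$$|\sigma_\ell-P(n/\ell^d)\mathrm{Id}|+|b_\ell-a(n/\ell^d)|>\eta$$
and that the following three conditions hold:

1. $Q(y+\Lambda)\le M\ell^d$.
2. The points within distance $4dR$ of $y+\partial\Lambda$ carry a load of at most $M\ell^{d-1}$.
3. No particle lies within distance $1/(M\ell^{d-1})$ of $y+\partial\Lambda$.

Each condition fails on a set of $y$ of relative volume at most $C/M$. It is therefore enough to show that $\mathbb E_f\langle\mathbf 1_{\mathcal B_y}\rangle\to0$.

Condition on $n$ and on the configuration outside $y+\Lambda$. Let $\nu$ be the corresponding conditional law under $\mu_N$, viewed on $\Lambda^n$. Let $\mathcal B\subset\Lambda^n$ be the section of $\mathcal B_y$, assumed non-empty. Let $\mathcal G$ be the set of configurations in the concentric cube of side $\ell-2R-2$ whose load is at most $M'\ell^d$.

For $M'$ large, depending on $M$, (1) gives $\ell^{-d}\log Z(\mathcal G)=-F(n/\ell^d)+o(1)$. The interaction with the outside vanishes on $\mathcal G$, and is $O(M\ell^{d-1})$ on $\mathcal B$. Lemma 10 then implies, by contradiction, that
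$$\nu(\mathcal B)/\nu(\mathcal G)\to0\quad\text{as }\ell\to\infty,\tag{12}$$
uniformly in $n$ and in the outside configuration.

Let $\Omega$ be the interior of $\Lambda^n$, with the collisions removed in case (S). It is connected because $d\ge2$. The set $\mathcal B\cup\mathcal G$ lies in a compact subset of $\Omega$ that depends only on $\ell,M,M',n$. Choose a smooth connected open set $\mathcal O\Subset\Omega$ containing this compact set. On $\mathcal O$, the energy including the outside interaction is bounded by a constant $C_{\ell,M}$. The Poincaré inequality on $\mathcal O$ gives
$$\begin{aligned}\int_{\mathcal B}f\,d\nu&\le\frac{2\nu(\mathcal B)}{\nu(\mathcal G)}\int_{\mathcal G}f\,d\nu+\frac2{\nu(\mathcal G)}\iint_{\mathcal B\times\mathcal G}\big(\sqrt f(x)-\sqrt f(x')\big)^2d\nu\,d\nu\\&\le\frac{2\nu(\mathcal B)}{\nu(\mathcal G)}\int f\,d\nu+C_{\ell,M}\int\sum_{x_i\in y+\Lambda}|\nabla_i\sqrt f|^2d\nu .\end{aligned}$$
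Integrate over the conditioning and average over $y$. The last term becomes at most $C_{\ell,M}\ell^dN^{-d}I(f)$, which vanishes as $N\to\infty$. We conclude by (12). ∎

### B.4 Proof of Proposition 5

Let $\vartheta(r)=r/(1+r)$, $h=\vartheta(\rho_\ell)$ and $t=2\varepsilon^2N^2$. Define
$$w=-\int_0^t\nabla e^{u\Delta}h\,du=:K*h .$$
Then $\operatorname{div}w=h-e^{t\Delta}h$. Gaussian bounds give $\|w\|_\infty\le C\varepsilon N$ and $|K(x)|\le C|x|^{1-d}$. The Calderón-Zygmund inequality gives $\|\nabla w\|_r\le C_r$ for all $r<\infty$.

Apply (6) to $v_i=(\psi*w)(x_i)$. The dependence of $h$ on $x_i$ contributes at most $C\sup|\psi*K|\int|\nabla\psi|\le C/\ell$ to $\operatorname{div}_iv_i$. By (3),
$$\big|\mathbb E_f\langle\nabla w:\psi*\sigma\rangle\big|\le C\varepsilon+C/\ell .$$
Lemma 11 and Hölder's inequality yield
$$\mathbb E_f\big\langle P(\rho_\ell)(h-e^{t\Delta}h)\big\rangle\le C\varepsilon+o(1),\tag{13}$$
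where $o(1)$ refers to $N\to\infty$ followed by $\ell\to\infty$, uniformly in $f$.

For a probability measure $\pi$ on $[0,\infty)$ with mean $\bar\pi$, set
$$\mathcal J(\pi)=\iint(P(r)-P(r'))(\vartheta(r)-\vartheta(r'))\,d\pi\,d\pi,\qquad\mathfrak m(\pi)=\int(1+r^{p(1+\delta)})\,d\pi .$$
We claim that, for $\Phi\in\{P,a\}$ and any $\eta>0$,
$$\Big|\int\Phi\,d\pi-\Phi(\bar\pi)\Big|\le\eta\,\mathfrak m(\pi)+C_\eta\,\mathcal J(\pi).\tag{14}$$
Suppose not. The left side is at most $C\mathfrak m^{1/(1+\delta)}$, so there is a sequence of counterexamples with $\mathfrak m$ bounded and $\mathcal J\to0$. Any weak limit has $\mathcal J=0$, and is therefore supported in an interval, possibly a point, on which $P$ is constant. On that interval $\Phi$ is affine. The left side of (14) then tends to $0$ along a subsequence, although it is at least $\eta$. This proves the claim.

Let $\pi_y$ be the law of $\rho_\ell(y')$ when $y'$ has density $k_\varepsilon(y-\cdot)$. Then $\mathbb E_f\langle\mathfrak m(\pi_y)\rangle\le C$, and $\mathbb E_f\langle\mathcal J(\pi_y)\rangle$ is twice the left side of (13). Hence
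$$\mathbb E_f\big\langle|k_\varepsilon*\Phi(\rho_\ell)-\Phi(k_\varepsilon*\rho_\ell)|\big\rangle\le C\eta+C_\eta(C\varepsilon+o(1)).$$
We combine this with Lemma 11. For fixed $\ell$ and $\varepsilon$, replacing $k_\varepsilon*\psi$ by $k_\varepsilon$ produces errors that vanish as $N\to\infty$. Letting $N\to\infty$, $\ell\to\infty$, $\varepsilon\to0$ and $\eta\to0$, in this order, proves the proposition. ∎

## C Appendix: proof of Proposition 6

We first show that every weak solution lies in $L^{p+1}([0,t_0]\times\mathbb T)$. Let $h=\kappa(za(\rho)-\rho)$, which is bounded in $L^2(\mathbb T)$, and let $m_t=\int\rho_t$. Denote spatial mollification by a superscript $\varepsilon$, and set $w=(-\Delta)^{-1}(\rho^\varepsilon-m)$. Then
$$\frac12\frac d{dt}\int(\rho^\varepsilon-m)w=-\int P(\rho)^\varepsilon\rho^\varepsilon+m\int P(\rho)+\int h^\varepsilon w .$$
Since $p\ge2$, this bounds $\iint P(\rho)^\varepsilon\rho^\varepsilon$ uniformly in $\varepsilon$. Fatou's lemma and Proposition 1 give $\rho\in L^{p+1}$ and $P(\rho)\in L^{(p+1)/p}$.

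We now use a variant of the classical duality method (see Vázquez, 2007). Let $\rho,\rho'$ be two solutions with the same initial value. Set $u=\rho-\rho'$ and $v=P(\rho)-P(\rho')$, so that $uv\ge0$. Let $h$ now denote the difference of the reaction terms. Extend $u$, $v$ and $h$ by zero to negative times, and denote space-time mollification by a subscript $\varepsilon$.

Fix $t<t_0$, $\eta>0$ and a smooth $J$ with $|J|\le1$. The function
$$\alpha=\frac{|v|_\varepsilon+\eta}{|u|_\varepsilon+\eta}$$
is smooth and positive. Let $\varphi$ solve $\partial_t\varphi+\alpha\Delta\varphi=0$ on $[-1,t]$, with terminal value $J$. The maximum principle gives $|\varphi|\le1$. Multiplying the equation by $\Delta\varphi$ gives $\iint\alpha(\Delta\varphi)^2\le\frac12\int|\nabla J|^2$. Therefore
$$\int u_\varepsilon(t)J=\iint(v_\varepsilon-\alpha u_\varepsilon)\Delta\varphi+\iint h_\varepsilon\varphi\le C_J\Big(\iint\frac{(v_\varepsilon-\alpha u_\varepsilon)^2}\alpha\Big)^{1/2}+\iint|h_\varepsilon| .$$
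By the choice of $\alpha$,
$$\frac{(v_\varepsilon-\alpha u_\varepsilon)^2}{\alpha}\le2(|u|_\varepsilon+\eta)(|v|_\varepsilon+\eta)-2u_\varepsilon v_\varepsilon .$$
The functions $u$ and $v$ lie in dual Lebesgue spaces, and $uv=|u||v|$. As $\varepsilon\to0$, the integral of the right side therefore converges to a quantity that is $O(\eta)$.

Let $\eta\to0$ and take the supremum over $J$. Since the reaction term is Lipschitz by Proposition 1, we obtain
$$\int|u(t)|\le\int_0^t\!\!\int|h|\le C\int_0^t\!\!\int|u| .$$
Gronwall's lemma gives $u=0$. ∎
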